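\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Hm}{H^{\min}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\Law}{\operatorname{Law}}

\title{Cutoff for ASEP and the Biased Card Shuffle\\ under Weak Asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Labb\'e and Lacoin proved in [LL20] that the exclusion process with $k$ particles on a segment of length $N$ has a cutoff when its bias $b\to0$ is much larger or much smaller than $(\log k)/N$. For the remaining regime they conjectured a formula for the mixing time at vanishing density. Using the G\"artner transform and heat kernel estimates, we prove their conjecture and find the mixing time at every density. We then show that the biased adjacent transposition shuffle has a cutoff for every vanishing bias. When $b=O(1/N)$ we also obtain its cutoff profile, which is Gaussian. This includes the unbiased shuffle.
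\end{abstract}

\tableofcontents

\section{Introduction}

The asymmetric simple exclusion process (ASEP) on a segment and the adjacent transposition shuffle are basic examples in the theory of mixing times. Without bias they relax diffusively, and they are mixed only when the fluctuations of the height function have reached equilibrium. With a fixed bias they relax ballistically, and they are mixed as soon as the macroscopic profile has arrived. This paper deals with weak asymmetry, where the two mechanisms compete.

Fix $b\in[0,1)$ and put
$$p=\tfrac12(1+b),\qquad q=\tfrac12(1-b),\qquad \lambda=p/q,\qquad \gamma=1-2\sqrt{pq}\cos(\pi/N).$$
The \emph{shuffle} is the following Markov chain on permutations $\sigma$ of $\{1,\dots,N\}$. At rate $1$ for each $x<N$, the labels $\sigma(x),\sigma(x+1)$ are put in increasing order with probability $p$ and in decreasing order with probability $q$. Its equilibrium is the Mallows measure $\pi(\sigma)\propto\lambda^{-\mathrm{inv}(\sigma)}$. If the $k$ largest labels are regarded as particles, we obtain \emph{ASEP} with $k$ particles, which jump to empty neighboring sites at rate $p$ to the right and $q$ to the left.

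Let $D_N(t)$ and $D_{N,k}(t)$ be the total variation distances to equilibrium of these chains at time $t$, maximized over the initial state. Let $t_N(\varepsilon)$ and $t_{N,k}(\varepsilon)$ be the first times at which they are at most $\varepsilon$. There is a \emph{cutoff} when the leading asymptotics of the mixing time does not depend on $\varepsilon\in(0,1)$. Below, $b$ and $k$ depend on $N$, and $N\to\infty$.

\begin{thm}[Main Result]\label{main}
Suppose that $k\le N/2$, $k\to\infty$, $k/N\to\alpha$, and $\frac{\log k}{2bN}\to\theta\in(0,\infty)$. Then for every $\varepsilon\in(0,1)$,
$$t_{N,k}(\varepsilon)\sim\tau_*\frac Nb,\qquad
\tau_*=\begin{cases}\big(\sqrt{\alpha+\theta}+\sqrt{1-\alpha}\big)^2,&2\alpha+\theta\le1,\\ 2(1+\theta),&2\alpha+\theta\ge1.\end{cases}$$
\end{thm}

For $\alpha=0$ and $\beta=1/(2\theta)$, this says that $N^{-2}(\log k)\,t_{N,k}(\varepsilon)$ tends to $2/\beta+1/\beta^2$ if $\beta\le1/2$, and to $(\sqrt2+2\sqrt\beta)^2/(4\beta^2)$ if $\beta\ge1/2$. That is the conjecture of [LL20]. The two theorems of that paper state that, for $b\to0$, $k\to\infty$ and $k/N\to\alpha\le1/2$,
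\begin{equation}\label{LL}
t_{N,k}(\varepsilon)\sim\big(\sqrt\alpha+\sqrt{1-\alpha}\big)^2\frac Nb\ \text{ if }bN\gg\log k,\qquad
t_{N,k}(\varepsilon)\sim\frac{\log k}{2\gamma}\ \text{ if }bN\ll\log k.
\end{equation}
Passing to subsequences, we conclude that ASEP has a cutoff whenever $b\to0$ and $k\wedge(N-k)\to\infty$. For the shuffle a single formula covers all regimes.

\begin{thm}[Extension to the Card Shuffle]\label{shuffle}
If $b\to0$, then for every $\varepsilon\in(0,1)$,
$$t_N(\varepsilon)\sim\frac{2bN+\log N}{b^2+\pi^2/N^2}.$$
\end{thm}

\begin{thm}[Cutoff Profile]\label{profile}
Suppose that $bN$ is bounded. For $r\in\mathbb R$ let
$$t(r)=\frac1\gamma\Big(\frac12\log\frac{\lambda^N-1}{\log\lambda}+r\Big),$$
where the quotient is read as $N$ if $b=0$. Then $D_N(t(r))\to\erf(e^{-r}/\sqrt8)$. In particular, for the unbiased shuffle,
$$D_N\Big(\frac{N^2}{\pi^2}(\log N+2r)\Big)\longrightarrow\erf\Big(\frac{e^{-r}}{\sqrt8}\Big).$$
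\end{thm}

We now compare these statements with earlier work. For $b=0$, Wilson [Wil04] found both mixing times up to a factor of two, and Lacoin [Lac16a] proved cutoff. Lacoin also found a Gaussian profile for symmetric exclusion on the circle [Lac16b], and cutoff for exclusion with uniform equilibrium is now known on a wide class of graphs [HKS26]. For fixed $b>0$, the order of the mixing time is due to [BBHM05] and cutoff to [LL19]. The profiles are then Tracy--Widom laws, GUE for ASEP [BN22] and GOE for the shuffle [Zha24]. For vanishing bias, [LP16] gives the order of the mixing time of ASEP, and [LL20] gives \eqref{LL}.

The case $bN\gg\log N$ of Theorem \ref{shuffle} follows quickly from these works. To our knowledge, its case $0<bN=O(\log N)$ is new, as are Theorem \ref{main} and Theorem \ref{profile}, the latter even for $b=0$. We do not determine the profile when $bN\to\infty$, nor the profile of ASEP.

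Our approach comes from the study of ASEP with boundary in [CS18, Par19], which builds on [Gar88, BG97]. The exponential of the height function solves an exact discrete stochastic heat equation, and both its mean and its noise can be controlled by heat kernel estimates. The point of [Par19] is that this remains true when the boundary creates mass. Here the gradient of the transform solves a Robin problem with killing at one end and branching at the other. Its parameters are of size $bN$ and may diverge, so we prove the kernel estimates that we need directly.

Several other tools are borrowed. The mean of the transform was used to bound mixing times in [LP16, LL19, LL20]. The idea of treating the area between two coupled interfaces as a supermartingale is from [Lac16a, LL20]. So is the reduction to a coarse skeleton by the censoring inequality of [PW13]. The symmetry between labels and positions comes from the Hecke algebra, see [DR00, BN22]. We add three ingredients:
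\begin{enumerate}
\item a truncated weight for the area, which accounts for the two cases in Theorem \ref{main};
\item a Lyapunov function which forces coalescence without any regularity estimate for the non-stationary interface;
\item a comparison of the skeleton of the shuffle with a deterministic translate of its equilibrium law.
\end{enumerate}

\noindent\textbf{Outline:} Section 2 introduces the couplings and the transform. Section 3 contains the heat kernel and equilibrium estimates. Theorems \ref{main}, \ref{shuffle} and \ref{profile} are proved in Sections 4, 5 and 6, respectively.

\section{Definition of the Model and the G\"artner Transform}

The letters $C,c$ denote positive constants that may change from line to line. They may depend on fixed parameters and on the bounds assumed for $b$, but not on $N$, on the sites, or on time. We write $\|\mu-\nu\|$ for total variation distance and $\ell=\log\lambda=2b+O(b^3)$.

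We assume $0<b\le1/4$. For fixed $N$, the distance $D_N(t)$ and the times in our theorems are continuous at $b=0$. The unbiased case therefore follows by replacing $b=0$ with a small enough positive sequence.

\begin{defn}[Height Functions]
For $0\le x,k\le N$, let $H(x,k)=\#\{y\le x:\sigma(y)>N-k\}$. We order permutations by pointwise comparison of $H$. The smallest is the identity, with height $\Hm(x,k)=(x+k-N)_+$. The largest is $\sigma^+(y)=N+1-y$, with height $x\wedge k$. We also put $d(x,k)=|x+k-N|$.
\end{defn}

When $k$ is fixed we drop it from the notation. Then $\eta(x)=H(x)-H(x-1)$ is the ASEP configuration, and we say that $H$ has a \emph{corner} at $x$ if $\eta(x)\ne\eta(x+1)$.

Let $E_x$ be the update at the bond $(x,x+1)$, so that the generator is $\mathcal L=\sum_x(E_x-I)$. For all $k$ at once, $E_x$ replaces $H(x)$ by $\max\{H(x-1),H(x+1)-1\}$ with probability $p$, and by $\min\{H(x-1)+1,H(x+1)\}$ with probability $q$. Both maps are increasing.

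\begin{defn}[Couplings]
In the \emph{sorting coupling}, all copies of the shuffle use the same clocks and coins. In the \emph{height coupling} of ASEP, there is an independent clock for each pair $(x,h)$. When it rings, $E_x$ is applied with a common coin to those copies that have $H(x)=h$.
\end{defn}

Both couplings preserve the order. For the second one, note that if two copies have different heights at $x$, then at most one of them moves, and by one unit. We write $H^+_t,H^-_t,H^\pi_t$ for the copies started from the largest state, the smallest state, and equilibrium.

\begin{lem}[G\"artner Transform]\label{gartner}
Let $Z(x)=\lambda^{H(x)}$. Then $Z(0)=1$, $Z(N)=\lambda^k$, and for $0<x<N$,
$$\mathcal LZ(x)=\mathcal AZ(x):=p\,\big(Z(x-1)-Z(x)\big)+q\,\big(Z(x+1)-Z(x)\big).$$
Consequently the equilibrium mean of $Z(x)$ is
$$\bar u(x,k)=1+\frac{(\lambda^x-1)(\lambda^k-1)}{\lambda^N-1}.$$
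\end{lem}

\begin{proof}
According as $(\eta(x),\eta(x+1))$ is $(1,0)$, $(0,1)$, or constant, both sides equal $Z(x)$ times $p(\lambda^{-1}-1)$, $q(\lambda-1)$, or $0$. The functions $1$ and $\lambda^x$ are annihilated by $\mathcal A$, which gives $\bar u$.
\end{proof}

Thus $Z_t$ solves a discrete heat equation driven by martingales. These are orthogonal at distinct sites, since an update changes only one site. We write $u_t(x,k)=\E\lambda^{H_t^+(x,k)}$.

\section{Heat Kernel Estimates}

\subsection{Bounded Interval Estimates}

Let $X$ be the walk on $\mathbb Z$ with generator $\mathcal A$. Let $P_t(x,y)$, for $0<x,y<N$, be its kernel when it is killed on $\{0,N\}$. Let $\hat P_t$ be its semigroup when it is stopped there instead.

\begin{prop}\label{kernel}
The following bounds hold for all $N\ge2$ and $t>0$.
\begin{enumerate}
\item[(a)] $\lambda^{|x-y|}P_t(x,y)\le Ce^{Cb^2t}(1+t)^{-1/2}$.
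\item[(b)] $\sum_y\lambda^{(y-x)/2}P_t(x,y)\le Ce^{-\gamma t}$, and $\lambda^{(y-x)/2}P_t(x,y)\le C(1+t)^{-1/2}e^{-\gamma t/2}$.
\item[(c)] If $f>0$ on $\{0,\dots,N\}$ and $f(y)\le\lambda^{|y-z|}f(z)$ for all $y,z$, then
$$P_t(x,y)f(y)\le C(t^{-1/2}+b)\,\hat P_tf(x).$$
\end{enumerate}
\end{prop}

\begin{proof}
(a) Bound $P_t$ by the whole-line kernel. Multiplying that kernel by $\lambda^{\pm(y-x)}$ gives the kernel of a walk with rates $p\lambda^{\mp1},q\lambda^{\pm1}$, times $\exp(t(p\lambda^{\mp1}+q\lambda^{\pm1}-1))\le e^{Cb^2t}$. The point probabilities of such a walk are at most $C(1+t)^{-1/2}$.

(b) Let $\nu=1-2\sqrt{pq}$. The matrix $\tilde P_t(x,y)=\lambda^{(y-x)/2}P_t(x,y)$ is $e^{-\nu t}$ times the kernel of a symmetric killed walk. Its operator norm is $e^{-\gamma t}$, and $\gamma-\nu\le CN^{-2}$. This proves the first bound for $t\le N^2$. For $t>N^2$, the row sum is at most
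$$\sqrt N\,e^{-\gamma(t-N^2)}\|\tilde P_{N^2}(x,\cdot)\|_2\le Ce^{-\gamma(t-N^2)}e^{-\nu N^2}\le Ce^{-\gamma t}.$$
The second bound follows from $\tilde P_t=\tilde P_{t/2}\tilde P_{t/2}$.

(c) Suppose first that $t\le t_0:=b^{-2}$. By (a), $P_t(x,y)f(y)\le Ct^{-1/2}f(x)$. The stopped walk has mean absolute displacement at most $bt+\sqrt t\le2/b$, so Jensen's inequality gives $\hat P_tf(x)\ge\lambda^{-2/b}f(x)\ge cf(x)$. For $t>t_0$, we then have
$$P_t(x,y)f(y)\le Cb\sum_zP_{t-t_0}(x,z)\hat P_{t_0}f(z)\le Cb\,\hat P_tf(x).\qedhere$$
\end{proof}

\begin{cor}\label{crude}
We have $\E[H_t^+-H_t^-](x,k)\le CN\lambda^{(N-d(x,k))/2}e^{-\gamma t}$. Hence $D_N(t)\le CN^3\lambda^{N/2}e^{-\gamma t}$.
\end{cor}

\begin{proof}
Let $W=(Z^+-Z^-)/(\lambda-1)$. Then $H^+-H^-\le\lambda^{-\Hm}W$, $\E W_t=P_tW_0$, and $W_0(y)\le N\lambda^{(y+k)/2}$. Apply Proposition \ref{kernel}(b), and note that $x+k-2\Hm=N-d$. For the second bound, sum over $x,k$ and use the sorting coupling.
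\end{proof}

Next let $R_t$ be the transition kernel of a single particle on $\{1,\dots,N\}$. It is reversible with respect to $\varpi(x)=(\lambda-1)\lambda^{x-1}/(\lambda^N-1)$. Conjugation by $\lambda^{x/2}$ turns it, up to a factor $e^{-\nu t}$, into the symmetric Robin heat kernel with boundary conditions $v(0)=\lambda^{-1/2}v(1)$ and $v(N+1)=\lambda^{1/2}v(N)$. The second of these is the branching condition of [Par19].

\begin{prop}\label{robin}
We have
\begin{equation}\label{ut}
u_t(x,k)=1+(\lambda^N-1)\sum_{y\le k}\sum_{z\le x}\varpi(y)R_t(y,z).
\end{equation}
The eigenvalues of $R_t$ other than $1$ are $e^{-\gamma_nt}$, where $\gamma_n=1-2\sqrt{pq}\cos(n\pi/N)$ and $1\le n<N$. Moreover, for $s\le t$,
\begin{equation}\label{dom}
\sum_yP_{t-s}(x,y)\big(u_s(y+1)-u_s(y-1)\big)\le u_t(x+1)-u_t(x-1).
\end{equation}
\end{prop}

\begin{proof}
Put $\nabla u(x)=u(x)-u(x-1)$. Since $-\mathcal Au(x)=p\nabla u(x)-q\nabla u(x+1)$ is the flux of a single particle, $\nabla u_t$ solves the forward equation of $R_t$. Its initial value is $(\lambda^N-1)\varpi(y)1_{\{y\le k\}}$, which proves \eqref{ut}. In the same way, the gradients of the functions $\lambda^{x/2}\sin(n\pi x/N)$ are eigenvectors with the stated eigenvalues.

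By reversal of paths, $P_r(x,y)$ is the probability that a free particle goes from $y$ to $x$ without leaving $\{1,\dots,N-1\}$. So it is at most $R_r(y,x)$, and also at most $R_r(y+1,x+1)$. As $\nabla u_s\ge0$, this gives \eqref{dom}.
\end{proof}

We can now bound the noise in the transform.

\begin{prop}\label{noise}
For the chain started from the largest state,
$$\E\Big(\sqrt{Z_t(x)}-\sqrt{u_t(x)}\Big)^2\le Cb\,(\sqrt t+bt)\,\big(u_t(x+1)-u_t(x-1)\big).$$
\end{prop}

\begin{proof}
The martingale $Y_s=\hat P_{t-s}Z_s(x)$ goes from $u_t(x)$ to $Z_t(x)$. For $\phi(z)=z\log z$ we have $\phi(z+\xi)-\phi(z)-\phi'(z)\xi\le\xi^2/z$. The value $Z(y)$ jumps only at a corner, and the square of the jump is then at most $CbZ(y)(Z(y+1)-Z(y-1))$. Therefore
$$\frac d{ds}\E\phi(Y_s)\le Cb\,\E\sum_y\frac{P_{t-s}(x,y)Z_s(y)}{Y_s}\,P_{t-s}(x,y)\big(Z_s(y+1)-Z_s(y-1)\big).$$
By Proposition \ref{kernel}(c), the quotient is at most $C((t-s)^{-1/2}+b)$. Apply \eqref{dom} and integrate over $s$. The result follows from $(\sqrt z-1)^2\le z\log z-z+1$, applied to $z=Z_t(x)/u_t(x)$.
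\end{proof}

\subsection{Equilibrium Estimates}

Let $\bar H=\log_\lambda\bar u$, which is defined for real $x,k\in[0,N]$. It is the finite-size form of the limit shape in [Sta09].

\begin{lem}\label{eq}
\begin{enumerate}
\item[(a)] $0\le\bar u\lambda^{-\Hm}-1\le\min\{1,\ell k\}\lambda^{-d}$.
\item[(b)] $\partial_x\partial_k\bar H\ge\lambda^{-d}/(4N)$. If $k\le N/2$, then $\partial_x\bar H$ and $1-\partial_x\bar H$ are at least $k\lambda^{-d}/(2N)$.
\item[(c)] In equilibrium, $\bar H-1\le\E H\le\bar H$ at each $(x,k)$, and for $y>0$,
$$\P(|H-\E H|\ge y)\le2\exp\Big(-\frac{y^2}{2k\lambda^{-d}+y}\Big).$$
\item[(d)] In equilibrium, if the number of particles (or of holes) in a set of sites has mean $\mu$, then it vanishes with probability at most $e^{-\mu}$.
\end{enumerate}
\end{lem}

\begin{proof}
The middle expression in (a) equals $(\lambda^x-1)(\lambda^k-1)/(\lambda^N-1)$ if $x+k\le N$. Otherwise it is given by the same formula with $N-x,N-k$ in place of $x,k$. In both cases it is at most $(1-\lambda^{-k})\lambda^{-d}$.

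For (b), compute
$$\partial_x\bar H=\frac{(\lambda^k-1)\lambda^x}{(\lambda^N-1)\bar u},\qquad1-\partial_x\bar H=\frac{\lambda^N-\lambda^k}{(\lambda^N-1)\bar u},\qquad\partial_x\partial_k\bar H=\frac{\ell\lambda^{x+k}}{(\lambda^N-1)\bar u^2}.$$
Then use $\bar u\le2\lambda^{\Hm}$, $1-\lambda^{-N}\le\ell N$, and $1-\lambda^{-j}\ge\frac jN(1-\lambda^{-N})$ for $0\le j\le N$.

In equilibrium, $\eta$ is a family of independent Bernoulli variables conditioned on their sum. Such a family is negatively associated [JP83]. So the number $Y$ of particles, or of holes, in any set satisfies $\E e^{sY}\le\exp((e^s-1)\E Y)$ for all real $s$. This gives (d), and Bernstein's inequality for $Y$.

Now $Y=H-\Hm$ counts the particles in $[1,x]$ if $x+k\le N$, and the holes in $(x,N]$ otherwise. Put $\bar Y=\bar H-\Hm=\log_\lambda\E\lambda^Y$. The last bound with $s=\ell$ and Jensen's inequality give $\frac\ell{\lambda-1}\bar Y\le\E Y\le\bar Y$. By (a), $\bar Y\le\min\{1/\ell,k\}\lambda^{-d}$. Since $\frac{\ell}{\lambda-1}\ge1-\ell$, this proves (c).
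\end{proof}

\section{Proof of Cutoff for the Exclusion Process}

In this section we assume the hypotheses of Theorem \ref{main}. In particular, $bN$ is of order $\log k$. Put
$$m(x)=k\lambda^{-d(x)},\qquad\hat m(x)=m(x)\vee1.$$
Up to factors $k^{o(1)}$, the quantity $\sqrt{\hat m(x)}$ is the smallest shift of $H(x)$ that can be detected in equilibrium.

\subsection{The Upper Bound}

Define the weight
$$w(x)=\frac{\lambda^{-\Hm(x)}}{\sqrt{\hat m(x)}}=\min\big\{1,\ k^{-1/2}\lambda^{(N-k-x)/2},\ \lambda^{N-k-x}\big\}.$$
Each function in the minimum satisfies $pw(x+1)+qw(x-1)\le w(x)$, so $w$ does too. Also $w(x)\le\lambda^{|x-y|}w(y)$.

Let $H\le H'$ be either of the pairs $(H^-,H^\pi)$ and $(H^\pi,H^+)$, under the height coupling. For $0<x<N$ put
$$G(x)=w(x)\frac{Z'(x)-Z(x)}{\lambda-1}\ge0,\qquad A=\sum_xG(x),\qquad B=\sum_xG(x)^2.$$
By Lemma \ref{gartner}, the drift of $G$ is $\mathcal A_wG$, where $\mathcal A_w(x,y)=w(x)\mathcal A(x,y)/w(y)$. The column sums of $\mathcal A_w$ are nonpositive, so $A_t$ is a supermartingale. Every copy of ASEP lies between $H^-$ and $H^+$. It is therefore enough to show that, for both pairs, $A$ has reached $0$ with probability tending to one.

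\begin{lem}\label{mean}
If $\tau>\tau_*$ and $t_1=\tau N/b$, then $\E A_{t_1}\le Nk^{-c_0}$ for some $c_0>0$ and all large $N$.
\end{lem}

\begin{proof}
Let $0<s\le1/2$. We have $w(x)\le k^{-s}\lambda^{s(N-k-x)}$, and
$$\frac{Z_0'(y)-Z_0(y)}{\lambda-1}\le k\lambda^{y\wedge k}\le k\lambda^{sy+(1-s)k}.$$
Comparing $P_t$ with the whole-line kernel,
$$\E G_{t_1}(x)\le k^{1-s}\lambda^{s(N-k)+(1-s)k}\exp\big(t_1(p\lambda^{-s}+q\lambda^s-1)\big).$$
Since $p\lambda^{-s}+q\lambda^s-1=-2b^2s(1-s)+O(b^3)$, the logarithm of the right side is
$$2bN\,s(1-s)\Big(\frac{\alpha+\theta}s+\frac{1-\alpha}{1-s}-\tau+o(1)\Big).$$
The minimum of $\frac{\alpha+\theta}s+\frac{1-\alpha}{1-s}$ over $0<s\le1/2$ is $\tau_*$.
\end{proof}

Let $\Gamma$ be the sum, over the possible transitions of the pair, of the rate times the square of the jump of $A$. The next lemma adds to $\sqrt A$ a small multiple of a negative Sobolev norm of $G$. The resulting function decreases both when $G$ is spread out, through $\Gamma$, and when it is concentrated, through $B$.

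\begin{lem}\label{lyap}
There is a function $\Psi$ of $G$ with $0\le\Psi\le2\sqrt A$ such that, whenever $A>0$, its drift satisfies
$$\mathcal L\Psi\le-cA^{-3/2}(\Gamma+bB)+Cb^2A^{1/2}.$$
\end{lem}

\begin{proof}
Let $S_t=e^{t\mathcal A_w}$. Its entries are nonnegative and its column sums are at most $1$. By Proposition \ref{kernel}(a), its entries are at most $Ce^{Cb^2t}t^{-1/2}$. Take $\kappa=C_1b^2$ with $C_1$ large, and put $\mathsf J=\int_0^\infty e^{-\kappa t}S_t^{\mathsf T}S_t\,dt$. Then
$$0\le\mathsf J(x,y)\le C_0/b,\qquad\mathcal A_w^{\mathsf T}\mathsf J+\mathsf J\mathcal A_w=\kappa\mathsf J-I.$$
Let $F=\langle G,\mathsf JG\rangle$, so that $0\le bF\le C_0A^2$. With $\epsilon_0=1/(48C_0)$, define
$$\Psi=A^{1/2}+\epsilon_0bFA^{-3/2},\qquad\Psi(0)=0.$$
This function is continuous on the cone $\{G\ge0\}$. Its derivative in the direction of the drift is
$$\Big(\tfrac12A^{-1/2}-\tfrac32\epsilon_0bFA^{-5/2}\Big)\sum_x\mathcal A_wG(x)+\epsilon_0bA^{-3/2}(\kappa F-B)\le Cb^2A^{1/2}-\epsilon_0bBA^{-3/2}.$$
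Everywhere on the cone, except at the origin,
$$\frac{\partial^2\Psi}{\partial G(x)^2}=-\tfrac14A^{-3/2}+\epsilon_0b\Big(2\mathsf J(x,x)A^{-3/2}-6(\mathsf JG)(x)A^{-5/2}+\tfrac{15}4FA^{-7/2}\Big)\le-\tfrac18A^{-3/2}.$$

A transition changes one coordinate $G(x)$, by an amount $\xi$ with $|\xi|\le w(x)\lambda^{H'(x)}$. If $\xi\ne0$, then $H(y)<H'(y)$ for some $y$ with $|y-x|\le1$. Then $A\ge w(y)\lambda^{H'(y)-1}\ge\lambda^{-3}|\xi|$. So the area stays below $CA$ along the jump, and the Taylor remainder of the jump is at most $-c\xi^2A^{-3/2}$. Summing over the transitions proves the lemma.
\end{proof}

The only regularity that we need concerns the stationary copy.

\begin{lem}\label{corners}
Fix $\delta\in(0,1)$. Uniformly in $t$, with probability tending to one, $A_t^2\le Ck^{2\delta}N\,\Gamma_tB_t$.
\end{lem}

\begin{proof}
Call $N^{-1}\sum_{x\in J}m(x)$ the mass of an interval $J$. Cut $\{1,\dots,N\}$ into at most $k$ intervals of mass between $k^\delta/4$ and $k^\delta/4+1$, and one final interval of smaller mass. By Lemma \ref{eq}(b)--(d), with probability at least $1-Cke^{-ck^\delta}$, each of the former contains both a particle and a hole of $H^\pi_t$. On this event, every interval on which $\eta^\pi_t$ is constant has mass less than $k^\delta$. We work on this event.

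Let $\mathcal S=\{x:H(x)<H'(x)\}$. Each connected component of $\mathcal S$ contains a corner of $H^\pi$. Otherwise $H^\pi$ would have constant slope $0$ or $1$ between the two adjacent points where $H=H'$, and the other copy would have to agree with it.

Given $y\in\mathcal S$, let $x$ be the nearest corner of $H^\pi$ in the same component. Then $\eta^\pi$ is constant on the $|x-y|$ sites that lead from $x$ to $y$. Since $m(z)\ge\lambda^{-|z-x|}m(x)$, the mass of these sites is at least
$$c\,\frac{m(x)}N\min\{|x-y|,1/b\}\ge c\,\frac{m(x)|x-y|}{bN^2}.$$
As $bN\le C\log k$ and $|x-y|\le N$, we obtain $|x-y|\le k^{2\delta}N/\hat m(x)$ for large $N$.

A corner of $H^\pi$ at $x\in\mathcal S$ flips at rate at least $q$, while the other copy stays put. This changes $A$ by at least $\hat m(x)^{-1/2}$. Summing over these corners,
$$|\mathcal S|\le3k^{2\delta}N\sum_x\hat m(x)^{-1}\le Ck^{2\delta}N\,\Gamma.$$
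Finally, $A^2\le|\mathcal S|B$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Take $t_1,c_0$ from Lemma \ref{mean}, with $c_0<1$. Let $\delta=c_0/4$ and $t_2=t_1+b^{-2}$, so that $t_2\sim t_1$. Let $\mathcal G_t$ be the event of Lemma \ref{corners}. Since $b\ge1/N$, on $\mathcal G_t$ we have
$$\Gamma+bB\ge2\sqrt{b\Gamma B}\ge ck^{-\delta}A/N.$$
For $t\ge t_1$ we have $\E\sqrt{A_t}\le(Nk^{-c_0})^{1/2}$. Integrating Lemma \ref{lyap} over $[t_1,t_2]$ therefore gives
$$\int_{t_1}^{t_2}\E\big[A_t^{-1/2};\ A_t>0,\ \mathcal G_t\big]\,dt\le CN^{3/2}k^{\delta-c_0/2}.$$
The state $A=0$ is absorbing, and $\P(A_t>N)\le k^{-c_0}$. Hence
$$\P(A_{t_2}>0)\le b^2\int_{t_1}^{t_2}\P(A_t>0)\,dt\le C(bN)^2k^{-c_0/4}+k^{-c_0}+\sup_t\P(\mathcal G_t^c)\longrightarrow0.\qedhere$$
\end{proof}

\subsection{The Lower Bound}

\begin{lem}\label{signal}
Let $\tau<\tau_*$ be close to $\tau_*$, and let $t=\tau N/b$. There are $c>0$ and a compact interval $I\subset(0,1-\alpha)$ of positive length such that, for large $N$,
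$$u_t(x)-\bar u(x)\ge b\,k^c\sqrt{\hat m(x)}\qquad\text{whenever }x/N\in I.$$
\end{lem}

\begin{proof}
Define
$$\mathcal E(\tau,a,a')=\alpha+\theta-\frac{(\tau+a'-a)^2}{4\tau}-\frac12(\theta-1+\alpha+a)_+,\qquad a_*=\max\{\alpha,1-\alpha-\theta\}.$$
In both cases of the definition of $\tau_*$, substitution gives $\mathcal E(\tau_*,a_*,\alpha)=0$. Since $\tau_*>1\ge|\alpha-a_*|$, the function $\mathcal E(\cdot,a_*,\alpha)$ is strictly decreasing near $\tau_*$. By continuity, we can choose $I$ and $a'\in(\alpha,1)$ such that $\mathcal E(\tau,a,a')\ge c$ for all $a\in I$.

Let $x=aN$ with $a\in I$. All terms in
$$u_t(x)-\bar u(x)=\sum_yP_t(x,y)\big(\lambda^{y\wedge k}-\bar u(y)\big)$$
are nonnegative. For $y=a'N+o(N)$,
$$\lambda^{y\wedge k}-\bar u(y)\ge\tfrac12(\lambda^k-1)\ge\frac{k\lambda^k}{4N}=b\,e^{2bN(\alpha+\theta+o(1))}.$$
Tilt the law of the walk by $e^{\vartheta X_t}$, with $\vartheta=b(\tau+a'-a)/\tau$. The tilted walk has drift $\vartheta-b+O(b^2)$ and variance $O(t)=o(N^2)$. By Kolmogorov's inequality, with probability at least $1/2$ it stays within $o(N)$ of the straight line from $x$ to $a'N$. It is then not killed. On this event, the density of the original law with respect to the tilted one is
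$$\exp\big(-t\vartheta^2/2+o(bN)\big)=\exp\Big(-2bN\Big(\frac{(\tau+a'-a)^2}{4\tau}+o(1)\Big)\Big).$$
Also $\log\hat m(x)=2bN((\theta-1+\alpha+a)_++o(1))$. Together these bounds give
$$u_t(x)-\bar u(x)\ge b\sqrt{\hat m(x)}\,e^{2bN(\mathcal E(\tau,a,a')+o(1))},$$
uniformly in $a\in I$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Take $t$ and $I$ as in Lemma \ref{signal}. On $NI$, the function $v=u_t-1$ is nondecreasing and lies between $b$ and $\lambda^k-1\le bk^C$. So $\log v$ increases by at most $C\log k\le CbN$ on this interval. By the pigeonhole principle, there is $x\in NI$ with
$$u_t(x+1)-u_t(x-1)\le Cb\,v(x).$$
Fix this $x$, and write $u_t(x)-\bar u(x)=bS$. Then $S\ge k^c\sqrt{\hat m}$. As $x\le N-k$, Lemma \ref{eq}(a) gives $\bar u\le2$ and $v\le Cb(\hat m+S)$.

If $Z_t\le u_t-bS/2$ at $x$, then $\sqrt{u_t}-\sqrt{Z_t}\ge bS/(4\sqrt{u_t})$. By Proposition \ref{noise} and $b^2t\le C\log k$,
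$$\P\big(Z^+_t(x)\le\bar u+bS/2\big)\le C\log k\,\frac{(2+bS)(\hat m+S)}{S^2}\le C\log k\,\big(k^{-c}+b\sqrt k\big)\longrightarrow0.$$
On the other hand, $Z(x)>\bar u+bS/2$ implies
$$H(x)\ge\bar H(x)+c\min\{S,1/b\}\ge\bar H(x)+k^{c'}\sqrt{\hat m}$$
for some $c'>0$. By Lemma \ref{eq}(c), the equilibrium probability of this event tends to $0$. Hence $D_{N,k}(t)\to1$.
\end{proof}

\section{Extension of Results to the Card Shuffle}

The height coupling does not lift to permutations, so a different argument is needed. Until the proof of Theorem \ref{shuffle} at the end of this section, we assume that $bN\le C\log N$. Put
$$K=\lfloor\log^2N\rfloor,\qquad x_i=\lfloor iN/K\rfloor,\qquad I_i=\{x_{i-1}+1,\dots,x_i\},\qquad s_N=N^2/\log^2N.$$
Note that $\lambda^{N/K}\to1$.

\begin{defn}[Skeleton]
The \emph{skeleton} of a permutation is the array $h_{ij}=H(x_i,x_j)$, regarded as a point of $\mathbb Z^V$ with $V=\{1,\dots,K-1\}^2$. Its boundary values, for $i$ or $j$ in $\{0,K\}$, are deterministic. Its \emph{cells} are
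$$M_{ij}=(\square h)_{ij}:=h_{ij}-h_{i-1,j}-h_{i,j-1}+h_{i-1,j-1}=\#\{y\in I_i:N+1-\sigma(y)\in I_j\}.$$
\end{defn}

In probabilities, $h$ and $h^+$ will denote the skeletons of $H_t^\pi$ and $H_t^+$ under the sorting coupling.

\begin{prop}\label{censor}
Uniformly in $t$,
$$D_N(t+2s_N)\le\sup_{\mathcal U}\big(\P(h^+\in\mathcal U)-\P(h\in\mathcal U)\big)+o(1),$$
where the supremum is over increasing subsets $\mathcal U$ of $\mathbb Z^V$.
\end{prop}

\begin{proof}
\emph{Step 1: the worst initial state is $\sigma^+$.} Let $T_j$ be the kernel that exchanges the labels $j,j+1$, with probability $1$ if this removes an inversion and with probability $1/\lambda$ otherwise. It preserves $\pi$.

It also commutes with each $E_x$. Indeed, if the labels at $x,x+1$ are $j,j+1$, then $E_x=qI+pT_j$ on the two states concerned. Otherwise, neither exchange affects the acceptance probability of the other.

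Every point mass is obtained from $\delta_{\sigma^+}$ by applying a sequence of kernels $T_j$. Since kernels contract total variation, $D_N(t)=\|\delta_{\sigma^+}e^{t\mathcal L}-\pi\|$.

\emph{Step 2: censoring.} We recall the argument of [PW13]. The operator $E_x$ is self-adjoint in $L^2(\pi)$ and preserves increasing functions. It is a conditional expectation over ordered pairs of states, so $\pi(fE_xg)\le\pi(fg)$ for increasing $f,g$. Thus, if $\mu$ has an increasing density, then so does $\mu E_x$, and $\mu E_x$ is stochastically smaller than $\mu$.

By induction on the updates, the law $\mu$ of the chain started from $\sigma^+$ has an increasing density. It is also stochastically smaller than the law $\mu'$ obtained by omitting some of the updates. Testing on $\{d\mu/d\pi\ge1\}$ gives $\|\mu-\pi\|\le\|\mu'-\pi\|$.

Omit the updates at $x_1,\dots,x_{K-1}$ during the first and last $s_N$ units of time. Apply Corollary \ref{crude} to each block $I_i$. Up to a total error $CKN^3e^{-c\log^2N}$, each of these two periods acts as the projection $\Pi$ which puts every block in equilibrium. Hence
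$$D_N(t+2s_N)\le\|\mu''-\pi\|+o(1),\qquad\mu''=\delta_{\sigma^+}\Pi e^{t\mathcal L}\Pi.$$
The first $\Pi$ does not alter the functions $H(\cdot,x_j)$, which evolve autonomously. The last $\Pi$ does not alter the skeleton. So the skeleton under $\mu''$ has the law of $h^+$.

\emph{Step 3: the density is an increasing function of the skeleton.} The density $f$ of $\mu''$ is increasing, and it is invariant under permutations of the positions within each $I_i$. It is also invariant under permutations of the labels within each set $N+1-I_j$. This is true for the density of $\delta_{\sigma^+}\Pi$, and it is preserved by every $E_x$, because invariance under exchanging $j,j+1$ means $T_jf=f$. Thus $f$ depends only on the skeleton.

Among permutations with a given skeleton, take one with the fewest inversions. It is increasing on each block of positions, and its inverse is increasing on each block of labels. Hence
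$$H(x,k)=\max\{H(x_{i-1},k),\,H(x_i,k)-(x_i-x)\}\qquad\text{for }x\in I_i,$$
and likewise in the variable $k$. So this permutation is an increasing function of the skeleton, and therefore so is $f$. Take $\mathcal U$ to be the upward closure of the set of skeletons with $f\ge1$.
\end{proof}

The equilibrium law of the skeleton, which we also denote by $\pi$, is explicit:
$$\pi(h)\propto\lambda^{-\sum_{i<i',\,j<j'}M_{ij}M_{i'j'}}\prod_{i,j}\prod_{n=1}^{M_{ij}}(1-\lambda^{-n})^{-1}.$$
To see this, split the inversions into three kinds. Those between labels of the same block contribute a constant factor. Those between different blocks of labels and different blocks of positions give the exponent. The remaining ones give a $\lambda^{-1}$-multinomial coefficient for each block of positions, by MacMahon's formula.

Let $v=(i,j)\in V$, with unit vector $e_v$. Adding $e_v$ raises $M_{ij}$ and $M_{i+1,j+1}$ by one, and lowers $M_{i,j+1}$ and $M_{i+1,j}$ by one. It raises the sum in the exponent by $M_{ij}+M_{i+1,j+1}+1$. Hence
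\begin{equation}\label{ratio}
\frac{\pi(h+e_v)}{\pi(h)}=\lambda\,\frac{(1-\lambda^{-M_{i,j+1}})(1-\lambda^{-M_{i+1,j}})}{(\lambda^{M_{ij}+1}-1)(\lambda^{M_{i+1,j+1}+1}-1)}.
\end{equation}

\begin{lem}\label{shift}
Let $m_v=N\lambda^{-d(x_i,x_j)}$, and fix $\delta>0$. If $m_v\ge N^\delta$, then
$$\|\Law(h+e_v)-\Law(h)\|\le CK/\sqrt{m_v}.$$
\end{lem}

\begin{proof}
By Lemma \ref{eq}(b) and (c), the four cells in \eqref{ratio} have mean at least $2L$, where $L=cm_v/K^2$. Apply Lemma \ref{eq}(c) at the nine grid points that bound these cells. It shows that all four cells are at least $L$, outside an event $\mathcal N$ of probability at most $Ce^{-cm_v/K^4}$.

Condition on all coordinates other than $h_v$. The ratio \eqref{ratio} decreases in $h_v$, so the conditional law is unimodal. Its distance from its unit translate is therefore the probability of its mode.

If the mode lies in $\mathcal N$, that probability is at most the conditional probability of $\mathcal N$. Otherwise, within distance $\sqrt L$ of the mode, the logarithm of \eqref{ratio} changes by at most $C(\ell+1/L)\le C/L$ per step. All these values then have comparable probabilities, and so the mode has probability at most $C/\sqrt L$. Averaging over the conditioning proves the lemma.
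\end{proof}

\begin{proof}[Proof of Theorem \ref{shuffle}]
Let $t_*=(\ell N+\log N)/(2\gamma)$, which is asymptotic to the time in the theorem. By passing to subsequences, we may assume that $bN/\log N\to\beta\in[0,\infty]$.

For the lower bound, project onto ASEP with $k=\lfloor N/2\rfloor$. Use Theorem \ref{main} if $0<\beta<\infty$, and \eqref{LL} otherwise. If $\beta=\infty$, the upper bound follows from Corollary \ref{crude}.

Suppose that $\beta<\infty$, and let $t=(1+\epsilon)t_*$ with $\epsilon>0$. Note that $s_N=o(t_*)$. By Corollary \ref{crude},
$$\E[h_v^+-h_v]\le CN^{-\epsilon/2}\sqrt{m_v}.$$
Put $g_v=\lfloor N^{-\epsilon/4}\sqrt{m_v}\rfloor$. By Markov's inequality, $h^+\le h+g$ outside an event of probability $CK^2N^{-\epsilon/4}$. If $g_v\ne0$, then $m_v\ge N^{\epsilon/2}$. So Lemma \ref{shift} and the triangle inequality give
$$\|\Law(h+g)-\Law(h)\|\le CK^3N^{-\epsilon/4}.$$
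For increasing $\mathcal U$ we deduce that
$$\P(h^+\in\mathcal U)\le\P(h+g\in\mathcal U)+o(1)\le\P(h\in\mathcal U)+o(1),$$
uniformly in $\mathcal U$. Proposition \ref{censor} completes the proof.
\end{proof}

\section{Identification of the Cutoff Profile}

We now assume that $bN\le C$, and we let $t=t(r)$. Then $\lambda^N\le C$, the gap $\gamma$ is of order $N^{-2}$, and $e^{-\gamma t}$ is of order $N^{-1/2}$. Define
$$\Delta(x,k)=\frac{u_t(x,k)-\bar u(x,k)}{\ell\,\bar u(x,k)}.$$
By Proposition \ref{kernel}(b), $|\Delta|\le C\sqrt N$. We first show that $H^+_t$ is close to $H^\pi_t+\Delta$, and then we compute the cost of this translation.

\begin{lem}\label{disc}
Fix $k$. Let $n_s$ be the number of sites at which $\eta^+_s\ne\eta^\pi_s$, under the sorting coupling. Then $\E n_s\le CNe^{-cs/N^2}$.
\end{lem}

\begin{proof}
Each discrepancy has a sign, and the two signs are equally numerous. None is ever created. When a bond between opposite discrepancies rings, both vanish. When a bond between equal discrepancies rings, we exchange their names with probability $1/2$. Across any other bond, a discrepancy jumps at rate $p$ or $q$.

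Match each positive discrepancy with a negative one. For a given pair, let $y$ be the distance between its members, and set $y=0$ once either has vanished. Let $\phi(y)=1-e^{-ay/N}$ with $a=4bN+1$. While $y>0$, the distance increases by one at rate at most $2p$, and it decreases at rate at least $2q$. So the drift of $\phi(y)$ is at most
$$2p\big(\phi(y+1)-\phi(y)\big)+2q\big(\phi(y-1)-\phi(y)\big)=-2e^{-ay/N}\Big(\cosh\frac aN-1-b\sinh\frac aN\Big)\le-\frac c{N^2}.$$
Hence, within time $CN^2$, each pair loses a member with probability at least $1/2$. The expected number of discrepancies is thus reduced by a factor $3/4$, whatever the starting state. Now iterate.
\end{proof}

\begin{prop}\label{rigid}
There is $c_1>0$ such that, with probability tending to one,
$$\max_{v\in V}|h^+_v-h_v-\Delta_v|\le N^{1/2-c_1}.$$
\end{prop}

\begin{proof}
Fix $k$, and let $W=(Z^+-Z^\pi)/(\lambda-1)$, so that $0\le W_s\le Cn_s$. By Duhamel's formula, $W_t$ is the sum of $P_tW_0$ and an orthogonal stochastic integral. Lemma \ref{eq}(c) shows that $W_0(y)$ has standard deviation at most $C\sqrt N$. So $P_tW_0(x)$ has standard deviation at most $C\sqrt Ne^{-\gamma t}\le C$.

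If the two configurations agree at $y$ and $y+1$, then an update at $y$ multiplies $W(y)$ by $1$ or $\lambda^{\pm1}$. This is a jump of at most $Cbn_s$. At the other bonds, of which there are at most $2n_s$, the jump is at most $C$. The brackets of the martingales therefore grow at total rate at most $C(Nb^2n_s^2+n_s)\le Cn_s$. By Proposition \ref{kernel}(b) and Lemma \ref{disc},
$$\operatorname{Var}W_t(x)\le C+CN\int_0^t\frac{e^{-\gamma(t-s)}}{1+t-s}\,e^{-cs/N^2}\,ds\le CN^{1-c},$$
since $t$ is of order $N^2\log N$.

By Chebyshev's inequality and Lemma \ref{eq}(c), with probability tending to one we have
$$W_t=\E W_t+O(N^{1/2-c'}),\qquad Z_t^\pi=\bar u\,(1+O(N^{-0.4}))$$
at all of the fewer than $K^2$ points of the skeleton. Insert these into
$$H^+_t-H^\pi_t=\log_\lambda\big(1+(\lambda-1)W_t/Z_t^\pi\big),$$
and use $(\lambda-1)\E W_t=u_t-\bar u=O(b\sqrt N)$.
\end{proof}

Put $a_i=(\lambda^{x_i}-1)/\sqrt{\lambda^N-1}$. On the skeleton we then have $\bar u_{ij}=1+a_ia_j$. Let
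$$\delta_i=a_i-a_{i-1}=\sqrt{\lambda^N-1}\;\varpi(I_i),\qquad(\mathcal Df)_i=\frac{f_{i+1}-f_i}{\delta_{i+1}}-\frac{f_i-f_{i-1}}{\delta_i}.$$
For arrays $g$ on $V$, extended by zero to the boundary, define $\mathsf Qg=\ell\,\bar u\cdot(\mathcal D\otimes\mathcal D)(\bar ug)$, with pointwise products. The matrix $\mathsf Q$ is symmetric. It has at most nine nonzero entries in each row, and these are $O(K^2/N)$. Summation by parts gives
\begin{equation}\label{form}
\langle g,\mathsf Qg\rangle=\ell\sum_{i,j=1}^K\frac{(\square(\bar ug))_{ij}^2}{\delta_i\delta_j}.
\end{equation}
The next lemma shows that the G\"artner transform also simplifies the equilibrium fluctuations. In the coordinates $a_i$, they are those of a pinned Brownian sheet.

\begin{lem}\label{lan}
Uniformly over skeletons with $|h-\bar H|_\infty\le N^{0.6}$ and integer arrays with $|g|_\infty\le C\sqrt N$,
$$\log\frac{\pi(h-g)}{\pi(h)}=\langle g,\mathsf Q(h-\bar H)\rangle-\tfrac12\langle g,\mathsf Qg\rangle+o(1).$$
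\end{lem}

\begin{proof}
On the box $|h-\bar H|_\infty\le2N^{0.6}$, all cells are at least $cN/K^2$ by Lemma \ref{eq}(b). So \eqref{ratio} gives $\log\pi(h)-\log\pi(h+e_v)=U_v(h)+O(K^2/N)$, where
$$U_v(h)=\log\frac{(\lambda^{M_{ij}}-1)(\lambda^{M_{i+1,j+1}}-1)}{(1-\lambda^{-M_{i,j+1}})(1-\lambda^{-M_{i+1,j}})}.$$
We regard $U_v$ as a function of real $h$. On the box, its second derivatives are $O(K^4/N^2)$.

Write $Z=\lambda^h$ and $\mu_{ij}=Z_{ij}Z_{i-1,j-1}-Z_{i-1,j}Z_{i,j-1}$. Let $Z^{(v)}$ be the $3\times3$ submatrix of $Z$ centered at $v$. By the Desnanot--Jacobi identity,
$$U_v=\log\frac{\mu_{ij}\,\mu_{i+1,j+1}}{\mu_{i,j+1}\,\mu_{i+1,j}}=\log\Big(1+\frac{Z_{ij}\det Z^{(v)}}{\mu_{i,j+1}\,\mu_{i+1,j}}\Big).$$
At $h=\bar H$, the matrix $Z=(1+a_ia_j)$ has rank two, and $\mu_{ij}=\delta_i\delta_j$. In particular $U_v(\bar H)=0$.

To differentiate, replace the three rows of $Z^{(v)}$ by the first row, the first divided difference, and the second difference $\mathcal D$. Do the same with the columns. This divides the determinant by $\delta_i\delta_{i+1}\delta_j\delta_{j+1}$. At $Z=\bar u$, the last row and column become zero, and the remaining $2\times2$ block has determinant $1$. Hence, to first order in $\zeta$,
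$$\det(\bar u+\zeta)^{(v)}=\delta_i\delta_{i+1}\delta_j\delta_{j+1}\,(\mathcal D\otimes\mathcal D\,\zeta)_v.$$
To first order, $\zeta=\ell\bar u\,(h-\bar H)$. So the derivative of $U$ at $\bar H$ is $\mathsf Q$, and on the box
$$\log\pi(h)-\log\pi(h+e_v)=\big(\mathsf Q(h-\bar H)\big)_v+O(K^4N^{-0.8}).$$
Sum this along a shortest lattice path from $h$ to $h-g$. The path has $O(K^2\sqrt N)$ steps, so the total error is $o(1)$.
\end{proof}

\begin{lem}\label{chi}
The number $\chi:=\langle\Delta,\mathsf Q\Delta\rangle$ tends to $e^{-2r}$.
\end{lem}

\begin{proof}
Let $\psi_1,\dots,\psi_{N-1}$ be the nonconstant eigenfunctions of $R_t$, orthonormal in $L^2(\varpi)$. Let $\bar\psi_n$ be the $\varpi$-average of $\psi_n$ over the blocks $I_i$. By \eqref{ut},
$$(\square(u_t-\bar u))_{ij}=(\lambda^N-1)\,\varpi(I_i)\varpi(I_j)\sum_ne^{-\gamma_nt}\,\bar\psi_n(I_i)\bar\psi_n(I_j).$$
So \eqref{form} gives
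$$\chi=\frac{\lambda^N-1}\ell\,\Big\|\sum_ne^{-\gamma_nt}\,\bar\psi_n\otimes\bar\psi_n\Big\|^2_{L^2(\varpi\otimes\varpi)}.$$
Averaging is a contraction, so the terms with $n\ge2$ have total squared norm at most $\sum_{n\ge2}e^{-2\gamma_nt}$. This is $o(e^{-2\gamma t})$, because $\gamma_n-\gamma\ge cn^2/N^2$ and $t/N^2\to\infty$.

The measure $\varpi$ is comparable to the uniform measure. The Poincar\'e inequality on each block therefore gives $\|\psi_1-\bar\psi_1\|^2\le C(N/K)^2\gamma\to0$. Hence $\chi\sim\ell^{-1}(\lambda^N-1)e^{-2\gamma t}=e^{-2r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
Let $\Xi(h)=\langle\Delta,\mathsf Q(h-\bar H)\rangle$ and $\mathcal B=\{|h-\bar H|_\infty\le N^{0.6}\}$. Fix $z\in\mathbb R$. By Lemma \ref{eq}(c), both $h$ and $h+\lfloor z\Delta\rfloor$ lie in $\mathcal B$ with probability tending to one. By Lemma \ref{lan}, uniformly on $\mathcal B$,
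$$\frac{\pi(h-\lfloor z\Delta\rfloor)}{\pi(h)}=\exp\big(z\,\Xi(h)-z^2\chi/2+o(1)\big).$$
Here the rounding contributes $O(K^4N^{-0.4})$ to the exponent. Summing against $\pi(h)$ over $\mathcal B$ shows that $\E[e^{z\Xi};\mathcal B]=e^{z^2\chi/2}+o(1)$ for every $z$. Thus $\Xi(h)$ converges in law to a centered Gaussian variable of variance $e^{-2r}$. Taking $z=1$, we get
\begin{equation}\label{tv}
\|\Law(h+\lfloor\Delta\rfloor)-\Law(h)\|=\E\big(1-e^{\Xi-\chi/2}\big)_++o(1)\longrightarrow\erf(e^{-r}/\sqrt8).
\end{equation}

For the lower bound, Proposition \ref{rigid} and the bounds on $\Delta$ and $\mathsf Q$ give $\Xi(h^+)=\Xi(h)+\chi+O(K^4N^{-c_1})$ with probability tending to one. Hence
$$D_N(t)\ge\P(\Xi(h^+)>\chi/2)-\P(\Xi(h)>\chi/2)\longrightarrow\erf(e^{-r}/\sqrt8).$$

For the upper bound, let $g$ be the constant array $\lceil N^{1/2-c_1}\rceil+1$. By Proposition \ref{rigid}, $h^+\le h+\lfloor\Delta\rfloor+g$ with probability tending to one. Every $m_v$ is of order $N$. So by Lemma \ref{shift}, adding $g$ changes the law of $h+\lfloor\Delta\rfloor$ by at most $CK^3N^{-c_1}$. Proposition \ref{censor} and \eqref{tv} now give
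$$\limsup_{N\to\infty}D_N(t(r)+2s_N)\le\erf(e^{-r}/\sqrt8).$$
Since $\gamma s_N\to0$, we have $t(r')+2s_N\le t(r)$ for $r'<r$ and large $N$. Apply the last bound at $r'$, use the monotonicity of $D_N$, and let $r'\uparrow r$.
\end{proof}

\begin{thebibliography}{BBHM05}

\bibitem[BBHM05]{BBHM05} I. Benjamini, N. Berger, C. Hoffman, E. Mossel. \textit{Mixing times of the biased card shuffling and the asymmetric exclusion process.} Trans. Amer. Math. Soc. 357, 2005.

\bibitem[BG97]{BG97} L. Bertini, G. Giacomin. \textit{Stochastic Burgers and KPZ equations from particle systems.} Comm. Math. Phys. 183, 1997.

\bibitem[BN22]{BN22} A. Bufetov, P. Nejjar. \textit{Cutoff profile of ASEP on a segment.} Probab. Theory Related Fields 183, 2022.

\bibitem[CS18]{CS18} I. Corwin, H. Shen. \textit{Open ASEP in the weakly asymmetric regime.} Comm. Pure Appl. Math. 71, 2018.

\bibitem[DR00]{DR00} P. Diaconis, A. Ram. \textit{Analysis of systematic scan Metropolis algorithms using Iwahori--Hecke algebra techniques.} Michigan Math. J. 48, 2000.

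\bibitem[Gar88]{Gar88} J. G\"artner. \textit{Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes.} Stochastic Process. Appl. 27, 1988.

\bibitem[HKS26]{HKS26} J. Hermon, G. Kozma, J. Salez. \textit{Universality of cutoff for the exclusion process.} arXiv:2609.31187, 2026.

\bibitem[JP83]{JP83} K. Joag-Dev, F. Proschan. \textit{Negative association of random variables, with applications.} Ann. Statist. 11, 1983.

\bibitem[Lac16a]{Lac16a} H. Lacoin. \textit{Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion.} Ann. Probab. 44, 2016.

\bibitem[Lac16b]{Lac16b} H. Lacoin. \textit{The cutoff profile for the simple exclusion process on the circle.} Ann. Probab. 44, 2016.

\bibitem[LL19]{LL19} C. Labb\'e, H. Lacoin. \textit{Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling.} Ann. Probab. 47, 2019.

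\bibitem[LL20]{LL20} C. Labb\'e, H. Lacoin. \textit{Mixing time and cutoff for the weakly asymmetric simple exclusion process.} Ann. Appl. Probab. 30, 2020.

\bibitem[LP16]{LP16} D. Levin, Y. Peres. \textit{Mixing of the exclusion process with small bias.} J. Stat. Phys. 165, 2016.

\bibitem[Par19]{Par19} S. Parekh. \textit{The KPZ limit of ASEP with boundary.} Comm. Math. Phys. 365, 2019. arXiv:1711.05297.

\bibitem[PW13]{PW13} Y. Peres, P. Winkler. \textit{Can extra updates delay mixing?} Comm. Math. Phys. 323, 2013.

\bibitem[Sta09]{Sta09} S. Starr. \textit{Thermodynamic limit for the Mallows model on $S_n$.} J. Math. Phys. 50, 2009.

\bibitem[Wil04]{Wil04} D. Wilson. \textit{Mixing times of lozenge tiling and card shuffling Markov chains.} Ann. Appl. Probab. 14, 2004.

\bibitem[Zha24]{Zha24} L. Zhang. \textit{Cutoff profile of the Metropolis biased card shuffling.} Ann. Probab. 52, 2024.

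\end{thebibliography}
\end{document}
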